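\documentclass[reqno,12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pT}{\mathsf{T}}
\newcommand{\pE}{\mathsf{E}}
\newcommand{\pP}{\mathsf{P}}
\newcommand{\pG}{\mathsf{G}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}

\title[Systoles of Typical Strata]
{Systoles of Typical Strata of Abelian Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Farb's problem of estimating the shortest closed Teichm\"uller geodesic in a stratum. For almost every stratum of Abelian differentials in genus $g$, its length is shown to be comparable to $1/\sqrt g$. The required pseudo-Anosov maps are first return maps for geodesic flows of negatively curved orbifolds, and their singularities are prescribed through a relative homology class.
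\end{abstract}
\maketitle
\thispagestyle{empty}

\section{Introduction}

Consider a partition $\kappa=(k_1,\dots,k_n)$ of $2g-2$ and the stratum $\HH(\kappa)$ of Abelian differentials of genus $g$ whose zeros have orders $k_1,\dots,k_n$. A closed orbit of the Teichm\"uller flow on $\HH(\kappa)$ corresponds to a pseudo-Anosov map $f$ which preserves a pair of oriented foliations with these singularities. The length of the orbit is $\log\lambda(f)$, where $\lambda(f)$ is the dilatation. The systole of the stratum is
\begin{align*}
	\sys(\kappa) := \min_f\, \log\lambda(f).
\end{align*}
Every stratum contains closed orbits \cite{MS93}.

When no condition is placed on the singularities, Penner \cite{Pen91} showed that the least value of $\log\lambda$ is comparable to $1/g$. This order is also attained with orientable foliations \cite{HK06}. Such maps are very special: once punctured at the singularities, the maps with $\log\lambda\le C/g$ have only finitely many mapping tori \cite{FLM11}.

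Farb \cite[Problem 7.5]{Far06} asked for upper and lower bounds when the singularities are prescribed. Computations in low genus appear in \cite{LT11}. In large genus, the closest results to ours are those of Boissy and Lanneau. They showed that dilatations in hyperelliptic components exceed $\sqrt2$ \cite{BL12}, and later found the systoles of these components exactly \cite{BL22}. They also gave examples in $\HH(g-1,g-1)$, for odd $g$, whose dilatations tend to one \cite{BL12}. These results concern strata with one or two zeros, whereas the number of strata grows exponentially in $\sqrt g$.

Here we solve Farb's problem, up to universal constants, for almost all strata of Abelian differentials. The answer lies midway between Penner's rate and the hyperelliptic one.
\begin{theorem}
There are constants $0<c<C$ such that, for every $A>0$, all but a proportion $O_A(g^{-A})$ of the partitions $\kappa$ of $2g-2$ satisfy
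\begin{align*}
	\frac{c}{\sqrt g} \le \sys(\kappa) \le \frac{C}{\sqrt g}.
\end{align*}
\end{theorem}
The strata to which the proof applies have many zeros, some of odd order, so they are connected \cite{KZ03}. Exceptions to the lower bound exist by \cite{HK06}. We do not decide whether the upper bound holds for every stratum, and we do not treat non-orientable foliations.

Let us describe the proof. The lower bound is a quick consequence of known results. A typical partition has about $\sqrt g$ distinct parts, so the punctured mapping torus has at least that many cusps, and the inequality of Kojima and McShane \cite{KM18} between entropy and volume applies. The content of the theorem is that this bound is attained.

For the upper bound we start from a flow. Take a system of closed geodesics on a negatively curved orbifold and charge an integer cost for crossing each of its edges in each direction. Under a conservation law at the double points, the costs define a homology class of the unit tangent bundle relative to the lifted geodesics. This class contains a Birkhoff section. The construction goes back to Birkhoff \cite{Bir17} and Brunella \cite{Bru94}, and we use, with multiplicities, the form given to it by Cossarini and Dehornoy \cite{CD16}. By a theorem of Fried \cite{Fri83}, the first return map is pseudo-Anosov. Its singularities are determined by the values of the class on meridians and longitudes, while $\log\lambda$ is the exponential growth rate of closed geodesics counted by cost.

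The task is then to design a system of curves which produces exactly the zeros of $\kappa$, with costs of order $\sqrt g$. Most zeros of large order are matched in pairs according to their residues modulo twice a suitable prime, and each pair is carried by one curve. Zeros of small order are gathered into blocks which the map permutes cyclically.

\begin{remark}
Both steps must be done with care to avoid logarithmic losses. A typical $\kappa$ has about $\sqrt g\log g$ parts, while the proof of the lower bound shows that our map can have only $O(\sqrt g)$ singular orbits. Moreover some of these orbits are short, and short orbits cost a logarithm, as in the work of Tsai \cite{Tsa09}. In our construction a short orbit requires an edge which is very cheap to cross. We surround the $i$-th cheapest of these with edges of cost about $\sqrt g\,(1+\log(\sqrt g/i))$. A typical partition has enough large parts to pay for this.
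\end{remark}

\section{Notation}\label{sec:notation}

\subsection{Strata}

Set $N:=\sqrt{2g-2}$, which is always assumed large. A zero of order $k$ is said to have \emph{size} $p:=k+1$. Its cone angle is $2\pi p$ and each foliation has $2p$ prongs there. A point of size one is regular. We denote by $\nu_p$ the number of zeros of size $p$. Since the orders add up to $2g-2$, the number of zeros of even size is even.

Set
\begin{align*}
	\delta := \frac{e^{-440}}{20},
	\qquad
	R_i := N\left( 4+\frac1{220}\log\frac Ni \right),
	\qquad 1\le i\le N.
\end{align*}
Given $\eps>0$, a zero is \emph{small} if its size is at most $\eps N$, and \emph{large} otherwise. The following lemma, proved in Section~\ref{sec:probability}, contains everything we use about typical partitions.

\begin{lemma}\label{lem:typical}
Let $\eps>0$ be sufficiently small and let $A>0$. All but a proportion $O_{\eps,A}(N^{-A})$ of the partitions of $2g-2$ have the following properties.
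\begin{enumerate}
\item[(a)] At least $N/4$ different sizes occur. At least $N$ zeros have size in $(\eps N,N]$. The sizes of the small zeros add up to at most $3\eps N^2$.
\item[(b)] Let $1\le i\le N$ and $s\in[R_i,84R_i]$ be integers, and let $q\in[11,N^2]$ be prime. There are at least $\delta\sqrt{Ni}$ integers $u\in[s/2-R_i/8,\,s/2)$ such that $u$ and $s-u$ both occur as sizes and are both coprime to $3q$.
\item[(c)] There is a prime $M\in[\eps^2N,2\eps^2N]$ which divides no size and satisfies
\begin{align*}
	\sum_{0.9M\le p<M}\min(\nu_p,\nu_{2M-p}) \ge \frac N{40},
	\qquad
	\sum_{a=1}^{M-1}|n_a-n_{2M-a}| \le 7\sqrt\eps\, N,
\end{align*}
where $n_a$ is the number of large zeros with size congruent to $a$ modulo $2M$.
\end{enumerate}
\end{lemma}

\subsection{Diagrams}

Let $\Gamma$ be a connected $4$-valent graph in a closed oriented surface, all of whose faces are discs. The \emph{degree} of a face is its number of sides, counted with multiplicity. Going straight on at each vertex decomposes $\Gamma$ into immersed closed \emph{curves}. A \emph{gate} is an edge together with a direction in which to cross it.

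\begin{definition}
A diagram is such a graph together with a positive integer $x(a)$, called the cost, for each gate $a$, subject to two conditions.
\begin{enumerate}
\item[(D1)] The sum of the two costs of an edge is constant along each curve. It is called the weight of the curve.
\item[(D2)] A small loop around a vertex has the same total cost in both directions.
\end{enumerate}
\end{definition}

Suppose that along each curve, with some orientation, the cost of crossing from right to left is constant, and so is the cost from left to right. We then say that the costs are \emph{constant}. Both conditions hold in this case.

The \emph{period} of an oriented curve is the total cost of the gates crossed by a parallel copy running just to its left. Each curve therefore has one weight and two periods, one for each orientation.

\subsection{Splicing}

A \emph{port} of odd weight $m$ is an oriented edge which lies between two distinct faces, and which costs $(m+1)/2$ to cross from right to left and $(m-1)/2$ from left to right.

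Two disjoint diagrams may be \emph{spliced} along ports of the same weight. Form the connected sum of the surfaces at the midpoints of the ports, so that the first half of each port continues into the second half of the other. The result is a diagram with the following features.
\begin{itemize}
\item The two curves through the ports become one curve of the same weight, and their periods add. Other weights and periods are unchanged.
\item The two faces on the left of the ports merge and their degrees add. The same holds on the right. Other faces are unchanged.
\item The two new edges are ports of weight $m$, lying between the merged faces.
\end{itemize}
When we splice several times at one port, it is understood that one of the new edges takes over as the port each time.

\section{Birkhoff sections and dilatations}\label{sec:sections}

\subsection{The flow}

Fix a diagram. Cut each face of degree $\ell$ into $\ell$ triangles meeting at its centre. Give each the hyperbolic metric with angle $2\pi/5$ at the centre and angles $\pi/4$ at the base. The curves become closed geodesics crossing at right angles. If $\ell<5$, declare the centre to be an orbifold point of order $5$. Let $\tilde F$ denote the face $F$ itself if $\ell\ge5$, and its $5$-fold cover branched at the centre if $\ell<5$.

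Near the centre of $\tilde F$ the metric is $d\rho^2+a^2\sinh^2\!\rho\,d\vartheta^2$ with $a\ge1$. As in \cite{GT87}, we replace $a\sinh\rho$ on a small interval by a function with positive second derivative which equals $\sinh\rho$ near zero. We obtain a closed oriented orbifold with a smooth metric of negative curvature. Each $\tilde F$ is a convex polygon, so a geodesic spends a bounded time in a face before leaving it.

The unit tangent bundle $Y$ is a closed oriented $3$-manifold, and the geodesic flow $\varphi_t$ is a transitive Anosov flow. Inside the contact plane, the stable and unstable lines are transverse to both the horizontal and the vertical lines. In particular they are orientable. Let $L\subset Y$ be the link of unit vectors tangent to the curves. It has one component for each oriented curve.

\subsection{The relative class}

For a gate $a$, let $W_a\subset Y$ be the closed rectangle of unit vectors based on its edge and pointing in the direction of crossing. The flow is transverse to the interior of $W_a$ and co-orients it. Set
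\begin{align*}
	W := \sum_a x(a)\,W_a.
\end{align*}

\begin{lemma}\label{lem:class}
The chain $W$ defines a class $\xi\in H_2(Y,L;\Z)\simeq H^1(Y\setminus L;\Z)$. Consider an oriented curve of weight $m$ and period $w$. For the corresponding component of $L$, the class $\xi$ takes the value $\pm m$ on a meridian, and the value $w$ on the longitude given by the stable direction.
\end{lemma}
\begin{proof}
The boundary of $W$ lies in $L$ and in the fibres over the vertices. The fibre over a vertex is cut by $L$ into four arcs. Take a direction in one of these arcs, and two short paths in that direction passing on either side of the vertex. Each crosses two gates, and the coefficient of the arc in $\partial W$ is the difference of their costs. If $m,m'$ are the weights at the vertex, then a path and its reverse together cost $m+m'$. The two directions of a small loop therefore cost $m+m'$ plus and minus this difference. The difference vanishes by (D2).

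A meridian at an interior point of an edge meets the two rectangles over that edge once each, with the same sign. This gives $\pm m$. The unit tangent vectors of a parallel copy of the curve form the horizontal longitude, whose intersection number with $W$ is $w$. The stable line is never horizontal, so the two longitudes are homotopic.
\end{proof}

\subsection{The first return map}

Let $\hat Y$ be the compact manifold obtained by blowing up each component of $L$ to a torus. The flow extends smoothly to $\hat Y$. We use the following result of Fried \cite{Fri83}. If the blown-up flow has a connected global cross section, then after collapsing each boundary circle to a point, the first return map is pseudo-Anosov. Its invariant foliations are the traces of the weak stable and weak unstable foliations.

\begin{proposition}\label{prop:map}
Suppose that some curve of a diagram has a period coprime to its weight. Then there is a pseudo-Anosov map $f$ of a closed connected oriented surface, preserving oriented foliations, with the following properties.
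\begin{enumerate}
\item[(i)] Each oriented curve of weight $m$ and period $w$ contributes $\gcd(m,w)$ points of size $w/\gcd(m,w)$. All other points are regular.
\item[(ii)] The remaining periodic orbits of $f$ correspond to the closed orbits $\sigma$ of $\varphi_t$ in $Y\setminus L$, and have period $\xi(\sigma)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We follow the usual averaging argument for cross sections \cite{Sch57,Fri82}. Represent $\xi$ by a smooth closed one-form $\omega$ on $\hat Y$. Consider an orbit segment of length $T$ in $Y\setminus L$ whose projection avoids the vertices. The integral of $\omega$ along it differs from the total cost of the gates crossed by an amount bounded independently of the segment. This cost grows at least linearly in $T$. Such segments are dense, so for $T$ large the integral is at least one along every orbit segment of length $T$ in $\hat Y$. The closed form
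\begin{align*}
	\frac1T\int_0^T\varphi_t^*\omega\,dt
\end{align*}
is then positive on the generator of the flow and has integer periods. It defines a fibration $\hat Y\to\R/\Z$ whose fibres are global cross sections. The hypothesis and Lemma~\ref{lem:class} show that $\xi$ is primitive, so the fibres are connected. Fried's result provides $f$, and (ii) is immediate. The orientations of the stable and unstable lines give invariant orientations of the foliations.

By Lemma~\ref{lem:class}, a fibre meets the boundary torus of an oriented curve in $\gcd(m,w)$ circles, which are permuted cyclically. The weak stable leaf of this orbit meets the torus in two longitudes. Each is a closed orbit and crosses the fibre $w$ times. Each circle therefore collapses to a point with $2w/\gcd(m,w)$ prongs.
\end{proof}

Thus a period coprime to the weight gives a single zero whose size is that period, while a period dividing the weight gives no zero at all.

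\subsection{Bounds on the dilatation}

Call a gate a \emph{loop} if it leads from a face of degree at least $5$ back to the same face. Suppose that certain loops have been designated as \emph{cheap}, at most one in each face. For a face $F$, let $x_F$ be the least cost of a gate which leaves $F$ and is not cheap. For $t>0$, set $K_F:=(1-e^{-tw})^{-1}$ if $F$ has a cheap loop of cost $w$, and $K_F:=1$ otherwise.

\begin{proposition}\label{prop:upper}
In Proposition~\ref{prop:map}, suppose that every face $F$ has degree at most $28$ and satisfies
\begin{align}\label{eq:kraft}
	28\,K_F\,e^{-tx_F}\le\tfrac12.
\end{align}
Then $\log\lambda(f)\le t$.
\end{proposition}
\begin{proof}
The number of periodic orbits of $f$ grows with exponential rate $\log\lambda(f)$, as follows from the Markov partitions of \cite[Expos\'e 10]{FLP79}. By Proposition~\ref{prop:map}(ii), it is enough to show that $\sum_\sigma e^{-t\xi(\sigma)}$ converges.

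Form a directed multigraph whose states are the gates. For a gate entering $F$, fix a lift to $\tilde F$ of the side of entry. Each side of $\tilde F$ then gives a transition to a gate leaving $F$. There are at most $28$ transitions from each state. At most one leads to a cheap loop, because $\tilde F=F$ when $F$ has a loop.

Push the closed geodesic underlying $\sigma$ slightly to its left, so that it avoids the vertices and the orbifold points. It traces a closed walk of total cost $\xi(\sigma)$. The walk determines the free homotopy class in the orbifold, and so determines $\sigma$. It therefore suffices to sum $e^{-t\cdot\mathrm{cost}}$ over closed walks.

The walks using only cheap loops contribute finitely many convergent geometric series. Any other closed walk splits into excursions, each consisting of some number of turns through a cheap loop, possibly none, followed by one other gate. By \eqref{eq:kraft}, the excursions from a given state contribute at most $1/2$. The closed walks with $j$ excursions thus contribute at most $2^{-j}$ times the number of gates.
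\end{proof}

\begin{proposition}\label{prop:lower}
If $d$ different sizes occur in $\kappa$, then $\sys(\kappa)\ge d/(6\pi N^2)$.
\end{proposition}
\begin{proof}
Puncture the surface at the zeros. Its Euler characteristic $\chi$ satisfies $|\chi|\le2N^2$. The mapping torus is hyperbolic with at least $d$ cusps, since zeros of different sizes lie in different orbits. By \cite{Ada88}, its volume is at least $dv_3$, where $v_3>1$ is the volume of the regular ideal tetrahedron. By \cite[Theorem 1]{KM18}, $\log\lambda\ge\vol/(3\pi|\chi|)$.
\end{proof}

With Lemma~\ref{lem:typical}(a), this gives the lower bound of the Theorem.

\section{Construction of the diagram}\label{sec:construction}

Fix $\eps>0$ small enough for Lemma~\ref{lem:typical} and for the finitely many numerical inequalities below. It is a universal constant. Let $\kappa$ satisfy (a), (b) and (c), and let $M$ be the prime in (c). We construct a diagram whose zeros, in the sense of Proposition~\ref{prop:map}, are exactly those of $\kappa$.

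\subsection{The pieces}\label{subsec:pieces}

We use four small diagrams. Their faces have degree at most $4$. Below, $m$ and $m'$ are odd and at least $3$.

\emph{The trefoil} $\pT(m)$ is the standard projection of the trefoil to the sphere, with constant costs $(m\pm1)/2$. Both periods equal $3m$. We single out two ports which border no common face: the inner edge of one bigon and the outer edge of another.

\emph{The ellipses} $\pE(m,m')$ are two ellipses on the sphere which cross at four points, with constant costs $(m\pm1)/2$ and $(m'\pm1)/2$. Both periods of the first equal $2m'$, and both periods of the second equal $2m$. We single out one port on each ellipse so that they border no common face: the outer edge of one bigon and the inner edge of the opposite bigon.

\emph{The pendant} $\pP$ lies on the torus $\R^2/\Z^2$. It consists of a horizontal curve of weight $m$, and a curve of direction $(1,2)$ and arbitrary weight $r$, which we call the \emph{new curve}. They meet in two vertices $v_1,v_2$. Let $x_j$ be the upward cost of the horizontal edge leaving $v_j$ to the east. Let $y_j$ be the eastward cost of the edge leaving $v_j$ upward. At both vertices, (D2) reads
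\begin{align}\label{eq:pendant}
	y_1-y_2=x_1-x_2.
\end{align}
We always take $x_1=(m+1)/2$, and use this edge as the port. The periods are
\begin{align*}
	&y_1+y_2,\quad 2r-y_1-y_2 &&\text{for the horizontal curve},\\
	&x_1+x_2,\quad 2m-x_1-x_2 &&\text{for the new curve}.
\end{align*}

\emph{The grid} $\pG$ lies on the torus and has constant costs. It consists of one horizontal curve $\beta$ and two parallel vertical curves $\zeta$ and $\gamma$. The single edge of $\gamma$ is the port. There are two square faces, and crossing $\beta$ upward leads from each face to itself. The costs are chosen in Subsection~\ref{subsec:blocks}.

Pendants allow us to raise periods without creating zeros.

\begin{lemma}\label{lem:fill}
Consider a curve with a port of weight $m$ and periods $a^+,a^-$. Let $w^+,w^-$ be integers with
\begin{align*}
	w^\pm\ge a^\pm+4m,
	\qquad
	w^++w^-\equiv a^++a^-\pmod{2m}.
\end{align*}
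By splicing at most one trefoil and one pendant at the port, we may change the periods to $w^+,w^-$. The new curve contributes no zeros, and all new costs are at least $(m-1)/2$.
\end{lemma}
\begin{proof}
Let the sign $+$ refer to the orientation of the port. If $w^+-a^+$ is even, splice $\pT(m)$, which adds the odd number $3m$ to both periods. The amounts $u^\pm$ still to be added are now odd and at least $m$, and $r:=(u^++u^-)/2$ is a multiple of $m$. Splice the pendant with this value of $r$ and with
\begin{align*}
	x_2=\frac{m-1}2,
	\qquad
	y_1=\frac{u^++1}2,
	\qquad
	y_2=\frac{u^+-1}2.
\end{align*}
Then \eqref{eq:pendant} holds, the periods increase by $u^\pm$, and the westward costs are $(u^-\mp1)/2$. Both periods of the new curve equal $m$, which divides its weight $r$.
\end{proof}

\subsection{Sorting the small zeros}

Set $H:=\lfloor N/200\rfloor$. By (c), we may reserve $3H$ disjoint pairs of zeros with sizes $(p,2M-p)$, where $0.9M\le p<M$. These zeros are small. We call the pairs \emph{spare}.

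We divide the other small zeros into \emph{blocks}. A block consists of $b$ zeros of the same size $p$, where $b$ is a power of $3$ and the \emph{mass} $w:=bp$ is at most $N$. For each $p$, let $j_p$ be the largest integer with $3^{j_p}p\le N$. Form as many blocks of $3^{j_p}$ zeros as possible; these have mass greater than $N/3$. Divide the remainder according to its expansion in base $3$, which gives at most two blocks for each smaller power.

If the number of large zeros is odd, we add one more block, consisting of a single large zero of size at most $N$. Such a zero exists by (a). The number of large zeros outside the blocks is then even.

By (a), the number $I$ of blocks satisfies
\begin{align}\label{eq:I}
	I\le 1+9\eps N+2\sum_{p\le\eps N}\log\frac Np\le\sqrt\eps\,N.
\end{align}
Order the blocks so that their masses satisfy $w_1\le\dots\le w_I$. Then
\begin{align}\label{eq:mass}
	w_i\ge i/4.
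\end{align}
Indeed, for $1\le x\le N/3$ there are at most $3x/2$ pairs $(p,j)$ with $3^jp\le x$, and so at most $3x+1\le4x$ blocks of mass at most $x$. If $w_i>N/3$, then \eqref{eq:mass} follows from $i\le N$.

\subsection{The chain}

The backbone of the diagram is a chain of curves $c_1,\dots,c_J$ with odd weights $m_1,\dots,m_J$. For $i\le I$, choose a prime $m_i\in[R_i,2R_i]$. For $i>I$, set $m_i:=M$. The number $J\ge I+2$ is fixed in Subsection~\ref{subsec:large}, and no earlier choice depends on it.

Take the pieces $\pE(m_i,m_{i+1})$ for $1\le i<J$, and splice the second port of each to the first port of the next. At this stage both periods of $c_i$ equal
\begin{align}\label{eq:chain}
	2(m_{i-1}+m_{i+1}),
	\qquad\text{where } m_0=m_{J+1}=0.
\end{align}
Each $c_i$ has a port, and no face borders the ports of two different curves. All further pieces are attached at these ports, so the curves $c_i$ may be treated independently.

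\subsection{The blocks}\label{subsec:blocks}

We treat $i=1,\dots,I+1$ in increasing order. At stage $i$, we choose at most two pairs of large zeros using (b). All their sizes will be at least $3N$, so none lies in a block. Fewer than $4i$ zeros have been chosen before any choice at stage $i$, and each excludes at most one value of $u$ in (b). By \eqref{eq:I}, we have $\delta\sqrt{Ni}\ge4i$ for $i\le I+1$. Unused zeros are therefore always available.

Let $i\le I$ and write $R=R_i$ and $m=m_i$. Suppose that the $i$-th block consists of $b$ zeros of size $p$, with mass $w=bp\le R/4$. Choose a prime $q\in[R/b,2R/b]$. Then $q\ge4p$, and in particular $q\ge11$. Set
\begin{align*}
	s:=(bq-w)+m\in[7R/4,\,4R].
\end{align*}
By (b), choose unused zeros of sizes $u$ and $s-u$, both coprime to $3q$, with $s/2-R/8\le u<s/2$. Give the grid $\pG$ the following costs.
\begin{center}
\renewcommand{\arraystretch}{1.25}
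\begin{tabular}{c|c|c|c}
	curve & weight & upward or eastward cost & periods\\
	\hline
	$\beta$ & $bq$ & $w$ & $u,\ s-u$\\
	$\zeta$ & $bq-w$ & $u-(m+1)/2$ & $w,\ bq-w$\\
	$\gamma$ & $m$ & $(m+1)/2$ & $w,\ bq-w$
\end{tabular}
\end{center}
The costs in the opposite directions are determined by the weights. The two costs of $\zeta$ are within $R/8+1/2$ of $(bq-w)/2\ge3R/8$. Hence every cost is at least $R/5$, except for the upward cost of $\beta$.

The periods of $\beta$ are coprime to its weight, so $\beta$ contributes the two chosen zeros. For $\zeta$, we have
\begin{align*}
	\gcd(w,\,bq-w)=b\gcd(p,q)=b.
\end{align*}
One orientation of $\zeta$ thus contributes $b$ zeros of size $p$, which is the block. The other contributes no zeros, since its period equals its weight.

Splice $\pG$ to one port of a trefoil $\pT(m)$, and splice the other port of the trefoil to the port of $c_i$. The two faces of $\pG$ now have degrees $6$ and $7$. They do not border the port of $c_i$, so they will not change again. We designate the two upward gates of $\beta$ as cheap loops. Every other gate leaving these two faces costs at least $R_i/5$.

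It remains to assign zeros to $c_i$. Since $R_{i-1}\le2R_i$ for $i\ge2$, its periods $a^\pm$ are at present at most $16R+6R+2R=24R$. Their sum is
\begin{align*}
	a^++a^-=4(m_{i-1}+m_{i+1})+6m+bq,
\end{align*}
which is odd. Choose $s'\in[80R,84R]$ congruent to this sum modulo $2m$. By (b), choose two unused zeros whose sizes are coprime to $m$, are at least $39R$, and add up to $s'$. Lemma~\ref{lem:fill} makes these sizes the periods of $c_i$, which then contributes the two zeros.

At stage $I+1$ there is no block. The curve $c_{I+1}$ has weight $M$ and two equal periods given by \eqref{eq:chain}. We assign it two zeros exactly as in the previous paragraph, with $R=R_{I+1}$ and $m=M$. This time the sum of their sizes is even.

\subsection{The remaining large zeros}\label{subsec:large}

Let $\mathcal L$ be the set of large zeros not yet used. By (a), $|\mathcal L|\ge N-1$.

\begin{lemma}\label{lem:parity}
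The set $\mathcal L$ contains an even number of zeros of even size, and an even number of zeros of odd size.
\end{lemma}
\begin{proof}
We removed $4I+2$ zeros from the even number of large zeros outside the blocks, so $|\mathcal L|$ is even. It is enough to check that an even number of zeros of even size lie outside $\mathcal L$.

The two sizes in a spare pair have the same parity, as do those assigned to $c_{I+1}$. Consider a stage $i\le I$. Exactly one size assigned to $c_i$ is even. As $b$, $q$ and $m$ are odd, we have $s\equiv p$ modulo $2$. If $p$ is odd, the block contains no zero of even size and $\beta$ carries one. If $p$ is even, the block contains an odd number of them and $\beta$ carries zero or two. In both cases the total for the stage is even.
\end{proof}

Call a pair of zeros \emph{matched} if the sum of their sizes is divisible by $2M$. Form as many disjoint matched pairs in $\mathcal L$ as possible. No size is congruent to $0$ or $M$ modulo $2M$. By (c) and \eqref{eq:I}, the number of zeros left over is therefore at most
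\begin{align*}
	7\sqrt\eps\,N+4I+3\le2H.
\end{align*}
By Lemma~\ref{lem:parity}, these may be grouped into pairs whose sizes have even sum. Call these pairs \emph{exceptional}. Declare enough matched pairs to be exceptional as well, so that there are exactly $H$ exceptional pairs.

Set $J:=I+1+|\mathcal L|/2$ and assign one pair to each of $c_{I+2},\dots,c_J$. By \eqref{eq:chain}, such a curve has two equal periods, namely $2M$ or $4M$. Every size in $\mathcal L$ exceeds $\eps N\ge50M$ and is coprime to $M$. If the pair is not exceptional, then Lemma~\ref{lem:fill} makes its sizes the periods of the curve, which contributes the pair.

Suppose that $c_i$ is assigned an exceptional pair, with sizes $w^+,w^-$. Choose an odd integer in $[12M,14M]$ congruent to $(w^++w^-)/2$ modulo $M$. Every large odd integer $n$ is a sum of three primes in $[n/4,n/2]$; see \cite{MMS17} for a much stronger statement. There are thus primes $r_1,r_2,r_3\in[3M,7M]$ with
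\begin{align}\label{eq:primes}
	2(r_1+r_2+r_3)\equiv w^++w^-\pmod{2M}.
\end{align}
For each of these three primes $r$, take an unused spare pair $(p,2M-p)$. Splice to $c_i$ the pendant with weights $M$ and $r$, and with
\begin{align*}
	x_2=p-x_1,
	\qquad
	y_2=\frac{r-1}2,
	\qquad
	y_1=y_2+x_1-x_2.
\end{align*}
Since $0.9M\le p<M$, all its costs are at least $M/3$. The new curve has periods $p$ and $2M-p$. These are smaller than its prime weight $r$, so it contributes the spare pair.

The periods of $c_i$ are now at most $4M+42M$. By \eqref{eq:primes}, their sum is congruent to $w^++w^-$ modulo $2M$. Lemma~\ref{lem:fill} changes them to $w^+,w^-$, and $c_i$ contributes the exceptional pair. As there are $H$ exceptional pairs, all $3H$ spare pairs are used.

\subsection{Proof of the upper bound}

Every zero of $\kappa$ has now been contributed exactly once, and no other zero has been created. The periods of $c_J$ are coprime to its weight. Proposition~\ref{prop:map} thus gives a pseudo-Anosov map $f$ with singularities $\kappa$, and the surface has genus $g$ by the Poincar\'e--Hopf formula.

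At most five pieces were spliced at the port of each $c_i$, in addition to the two pairs of ellipses. Every face is therefore a union of at most seven faces of pieces, and has degree at most $28$.

We check \eqref{eq:kraft} for $t:=C_0/N$, where $C_0:=1100\,\eps^{-2}$. If $F$ has no cheap loop, then $x_F\ge M/3\ge\eps^2N/3$, and so
\begin{align*}
	K_F\,e^{-tx_F}\le e^{-1100/3}.
\end{align*}
Otherwise $F$ belongs to the $i$-th block for some $i\le I$. By \eqref{eq:mass} and the bound $x_F\ge R_i/5$,
\begin{align*}
	K_F\le1+\frac1{tw_i}\le\frac{2N}i,
	\qquad
	e^{-tx_F}\le e^{-4C_0/5}\Bigl(\frac iN\Bigr)^{C_0/1100}\le e^{-880}\,\frac iN.
\end{align*}
In both cases \eqref{eq:kraft} holds. Proposition~\ref{prop:upper} gives $\sys(\kappa)\le C_0/N$. The Theorem follows once Lemma~\ref{lem:typical} is established.

\section{Matters of probability}\label{sec:probability}

\subsection{The independent model}

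We use the conditioning device of Fristedt \cite[Section 4]{Fri93}. Set $\theta:=\pi/(\sqrt6N)$, so that $1.2<\theta N<1.3$. Let the $\nu_p$, $p\ge2$, be independent geometric variables with
\begin{align*}
	\mathbb P(\nu_p\ge j)=e^{-\theta(p-1)j},
	\qquad j=0,1,2,\dots
\end{align*}
Conditioned on $\sum(p-1)\nu_p=2g-2$, they describe a uniformly random partition, and this event has probability comparable to $N^{-3/2}$. Call an event \emph{negligible} if its probability is $O_{\eps,A}(N^{-A})$ for every $A$. It suffices to show that the failure of (a), (b) or (c) is negligible in the independent model.

We repeatedly use the following consequence of the Marcinkiewicz--Zygmund and Markov inequalities.
\begin{itemize}
\item[$(*)$] Consider a sum of at most $N$ independent variables whose moments of each order are bounded independently of $N$. For each fixed $\eta>0$, a deviation from the mean by more than $\eta N$ is negligible.
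\end{itemize}
Recall also that a geometric variable with ratio $e^{-y}$ has mean between $1/y-1/2$ and $1/y$, and variance at most $1/y^2$.

\subsection{Proof of Lemma~\ref{lem:typical}}

\begin{proof}[Proof of \textup{(a)}]
Each size $2\le p\le N$ occurs with probability at least $e^{-1.3}>0.27$. The expected number of zeros with size in $(\eps N,N]$ is at least
\begin{align*}
	\sum_{\eps N<p\le N}\left(\frac N{1.3\,p}-\frac12\right)\ge2N
\end{align*}
when $\eps$ is small, and these $\nu_p$ have moments bounded in terms of $\eps$. Finally, $p\nu_p/N$ has mean at most $2$, and exceeds $x$ with probability at most $e^{-x/2}$. The three claims follow from $(*)$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Fix $i$, $s$ and $q$. There is a residue class modulo $3$ in which neither $u$ nor $s-u$ is divisible by $3$. It contains at least $R_i/24-1$ integers of the given interval. Among any $q$ consecutive terms of this progression, at most two have $u(s-u)$ divisible by $q$. Since $q\ge11$, at least $R_i/40\ge N/10$ values of $u$ satisfy the coprimality conditions.

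For each of them, both sizes occur with probability
\begin{align*}
	e^{-\theta(s-2)}\ge e^{-110R_i/N}=e^{-440}\sqrt{i/N}.
\end{align*}
These events are independent because the pairs $\{u,s-u\}$ are disjoint. The expected number of successes is at least $2\delta\sqrt{Ni}$. By Chernoff's bound, there are fewer than $\delta\sqrt{Ni}$ with probability at most $e^{-\delta\sqrt N/4}$. We conclude by summing over the polynomially many triples $(i,s,q)$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Let $\mathcal M$ be the set of primes in $[\eps^2N,2\eps^2N]$. Its cardinality is at least a constant multiple of $\eps^2N/\log N$.

We first find $M\in\mathcal M$ dividing no size. The occurrence of a size greater than $N^{3/2}$ is negligible. For $M\in\mathcal M$, consider the event that no multiple of $M$ up to $N^{3/2}$ occurs as a size. These events are independent, since no integer up to $N^{3/2}$ is divisible by two primes of $\mathcal M$. Each has probability at least $\prod_{j\ge1}(1-e^{-\eps^2j})>0$. It is therefore negligible that all of them fail.

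We next show that the two inequalities hold for every $M\in\mathcal M$. The estimates are uniform in $M$, so we may fix $M$ and take a union bound.

For $0.9M\le p<M$, the variables $\min(\nu_p,\nu_{2M-p})$ are independent and geometric with ratio $e^{-\theta(2M-2)}$. Their moments are bounded in terms of $\eps$. For small $\eps$, each has mean at least $N/(3M)$, so their sum has mean at least $N/31$. The first inequality follows from $(*)$.

For $p>\eps N$, the mean of $\nu_p$ decreases with $p$ and is at most $1/\eps$. Any two residue classes modulo $2M$ interlace, so
\begin{align*}
	|\mathbb E\,n_a-\mathbb E\,n_{2M-a}|\le\eps^{-1}.
\end{align*}
In the same range the variance of $\nu_p$ is at most $N^2/p^2$, whence
\begin{align*}
	\operatorname{Var}n_a
	\le N^2\left(\frac1{(\eps N)^2}+\frac1{2M\cdot\eps N}\right)
	\le\eps^{-3}.
\end{align*}
It follows that $\mathbb E|n_a-n_{2M-a}|\le3\eps^{-3/2}$. The sum over $1\le a<M$ thus has mean at most $6\sqrt\eps\,N$, and its terms are independent. Each $n_a$ is a sum of independent geometric variables with ratios at most $e^{-\eps}$, and its mean is bounded in terms of $\eps$. Its moments are therefore also bounded in terms of $\eps$. The second inequality follows from $(*)$.
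\end{proof}

\begin{thebibliography}{MMS17}

\bibitem[Ada88]{Ada88}
C.~C. Adams. Volumes of $N$-cusped hyperbolic $3$-manifolds. \emph{J. London Math. Soc. (2)}, 38:555--565, 1988.

\bibitem[Bir17]{Bir17}
G.~D. Birkhoff. Dynamical systems with two degrees of freedom. \emph{Trans. Amer. Math. Soc.}, 18:199--300, 1917.

\bibitem[BL12]{BL12}
C.~Boissy and E.~Lanneau. Pseudo-Anosov homeomorphisms on translation surfaces in hyperelliptic components have large entropy. \emph{Geom. Funct. Anal.}, 22:74--106, 2012.

\bibitem[BL22]{BL22}
C.~Boissy and E.~Lanneau. Length spectrum of hyperelliptic components. \emph{J. Eur. Math. Soc.}, 24:1839--1892, 2022.

\bibitem[Bru94]{Bru94}
M.~Brunella. On the discrete Godbillon--Vey invariant and Dehn surgery on geodesic flows. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 3:335--344, 1994.

\bibitem[CD16]{CD16}
M.~Cossarini and P.~Dehornoy. Intersection norms on surfaces and Birkhoff cross sections. arXiv:1604.06688, 2016.

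\bibitem[Far06]{Far06}
B.~Farb. Some problems on mapping class groups and moduli space. In \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, pages 11--55. Amer. Math. Soc., 2006.

\bibitem[FLM11]{FLM11}
B.~Farb, C.~J. Leininger, and D.~Margalit. Small dilatation pseudo-Anosov homeomorphisms and $3$-manifolds. \emph{Adv. Math.}, 228:1466--1502, 2011.

\bibitem[FLP79]{FLP79}
A.~Fathi, F.~Laudenbach, and V.~Po\'enaru. \emph{Travaux de Thurston sur les surfaces}. Ast\'erisque 66--67, 1979.

\bibitem[Fri82]{Fri82}
D.~Fried. The geometry of cross sections to flows. \emph{Topology}, 21:353--371, 1982.

\bibitem[Fri83]{Fri83}
D.~Fried. Transitive Anosov flows and pseudo-Anosov maps. \emph{Topology}, 22:299--303, 1983.

\bibitem[Fri93]{Fri93}
B.~Fristedt. The structure of random partitions of large integers. \emph{Trans. Amer. Math. Soc.}, 337:703--735, 1993.

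\bibitem[GT87]{GT87}
M.~Gromov and W.~Thurston. Pinching constants for hyperbolic manifolds. \emph{Invent. Math.}, 89:1--12, 1987.

\bibitem[HK06]{HK06}
E.~Hironaka and E.~Kin. A family of pseudo-Anosov braids with small dilatation. \emph{Algebr. Geom. Topol.}, 6:699--738, 2006.

\bibitem[KM18]{KM18}
S.~Kojima and G.~McShane. Normalized entropy versus volume for pseudo-Anosovs. \emph{Geom. Topol.}, 22:2403--2426, 2018.

\bibitem[KZ03]{KZ03}
M.~Kontsevich and A.~Zorich. Connected components of the moduli spaces of Abelian differentials with prescribed singularities. \emph{Invent. Math.}, 153:631--678, 2003.

\bibitem[LT11]{LT11}
E.~Lanneau and J.-L. Thiffeault. On the minimum dilatation of pseudo-Anosov homeomorphisms on surfaces of small genus. \emph{Ann. Inst. Fourier}, 61:105--144, 2011.

\bibitem[MMS17]{MMS17}
K.~Matom\"aki, J.~Maynard, and X.~Shao. Vinogradov's theorem with almost equal summands. \emph{Proc. London Math. Soc. (3)}, 115:323--347, 2017.

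\bibitem[MS93]{MS93}
H.~Masur and J.~Smillie. Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms. \emph{Comment. Math. Helv.}, 68:289--307, 1993.

\bibitem[Pen91]{Pen91}
R.~C. Penner. Bounds on least dilatations. \emph{Proc. Amer. Math. Soc.}, 113:443--450, 1991.

\bibitem[Sch57]{Sch57}
S.~Schwartzman. Asymptotic cycles. \emph{Ann. of Math. (2)}, 66:270--284, 1957.

\bibitem[Tsa09]{Tsa09}
C.-Y. Tsai. The asymptotic behavior of least pseudo-Anosov dilatations. \emph{Geom. Topol.}, 13:2253--2278, 2009.

\end{thebibliography}
\end{document}
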